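\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Energy-critical focusing NLS with arbitrary data]{Scattering or finite time blow-up below the ground state for the energy-critical focusing NLS, without symmetry or decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the focusing, $\dot H^1$ critical Schr\"odinger equation
\begin{equation*}\tag{CP}
\begin{cases}
i\partial_tu+\Delta u+|u|^{\frac4{N-2}}u=0,& (t,x)\in\RR\times\RR^N,\quad N\ge3,\\
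u|_{t=0}=u_0\in\dot H^1(\RR^N).
\end{cases}
\end{equation*}
Its solution lives on a maximal interval $(-T_-,T_+)$ and conserves the energy $E(u)=\frac12\int|\nabla u|^2-\frac1{2^*}\int|u|^{2^*}$, where $2^*=\frac{2N}{N-2}$. The ground state
\[
W(x)=\Bigl(1+\frac{|x|^2}{N(N-2)}\Bigr)^{-(N-2)/2}
\]
is a stationary solution.

Suppose that $E(u_0)<E(W)$. Kenig and Merle \cite{KM} proved that $u$ is global and scatters if $\|\nabla u_0\|_2<\|\nabla W\|_2$, $u_0$ is radial and $N=3,4,5$. The symmetry assumption was removed by Killip and Visan \cite{KV} for $N\ge5$, by Dodson \cite{D} for $N=4$, and in recent preprints of Su and Zhao \cite{SZ} and of Chung and Han \cite{CH} for $N=3$.

When $\|\nabla u_0\|_2>\|\nabla W\|_2$, much less has been known. Finite time blow-up is obtained in \cite{KM} if $|x|u_0\in L^2$, or if $u_0\in L^2$ is radial, following Glassey \cite{G} and Ogawa and Tsutsumi \cite{OT}. Ma, Miao, Yang, Zhang and Zheng \cite{MMYZZ} recently extended this to all radial data. For general data and $N\ge5$ they showed that $\limsup_{t\uparrow T_+}\|\nabla u(t)\|_2\ge(\frac N{N-2})^{(N-2)/4}\|\nabla W\|_2$. This leaves room for global solutions, even bounded ones.

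We remove all the extra hypotheses (see Corollary \ref{cor:blow}).

\begin{theorem}\label{main}
Let $N\ge3$, $u_0\in\dot H^1(\RR^N)$ and $E(u_0)<E(W)$. If $\|\nabla u_0\|_2>\|\nabla W\|_2$, then $T_-<\infty$ and $T_+<\infty$. Consequently, the following are equivalent:
\begin{enumerate}[i)]
\item $T_+=\infty$ or $T_-=\infty$;
\item $\|\nabla u_0\|_2<\|\nabla W\|_2$;
\item $u$ is global, and $\|u(t)-e^{it\Delta}u_\pm\|_{\dot H^1}\to0$ as $t\to\pm\infty$ for some $u_\pm\in\dot H^1$.
\end{enumerate}
\end{theorem}

The implication ii)$\Rightarrow$iii) is the theorem of \cite{KV,D,SZ,CH}, and it is used nowhere else in the paper. In particular, every solution of negative energy blows up in finite time. The energy condition cannot be relaxed to $E(u_0)\le E(W)$: the solution $W^+$ of Duyckaerts and Merle \cite{DM} has the energy of $W$, a larger gradient, and $T_+=\infty$. We do not classify the solutions at that energy. The method does give a bound valid at all energies (see Corollary \ref{cor:bound}).

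\begin{theorem}\label{second}
Let $N\ge3$ and $u_0\in\dot H^1(\RR^N)$. If $T_+=\infty$, then
\[
\liminf_{t\to+\infty}\|\nabla u(t)\|_2^2\le2(N-1)E(u_0).
\]
\end{theorem}

The closest antecedents concern $H^1$ subcritical equations. Holmer and Roudenko \cite{HR} proved a ``blow-up or grow-up'' alternative for the cubic equation in $\RR^3$ (see also \cite{DWZ}), and conjectured that blow-up always occurs in finite time. This was recently proved by Yang \cite{Y}, and extended by Liu and Yang \cite{LY} to critical regularities $0<s_c\le1/2$; for $s_c=0$ see \cite{X}. In \cite{Y,LY} the virial multiplier is obtained from a one-dimensional marginal of $|u|^2$ by a convex minimization, so that its time derivative has a good sign. We use this idea too. As explained in \cite[Remark 3.3]{LY}, the slice estimate behind that argument fails for $s_c>1/2$. Here $s_c=1$, and the mass may be infinite.

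A bubble of radius $r$ has mass of order $r^2$, so $u$ can concentrate along long filaments at almost no cost in mass. We therefore do not look for a multiplier whose gradient is the identity wherever $u$ concentrates. We give up one direction, which may vary from point to point. In section 3 we show that the other $N-1$ directions still detect the exact threshold $E(W)$. In section 4 we introduce space-time boxes adapted to the motion of the mass. In section 5 we find boxes inside which the mass or the energy concentrates on a set with small planar projections. In section 6 each such box provides a two-dimensional multiplier, and these are superposed.

Some of the tools have relatives elsewhere, although we prove all that we need. Sobolev's inequality is combined with a dilation in one direction in \cite{SZ}, on the scattering side. Mass flux estimates replace mass conservation in \cite{MR,MMYZZ}. Lemma \ref{lem:planar} is akin to Allard's constancy lemma \cite{Al} and to the constructions of Alberti, Cs\"ornyei and Preiss \cite{ACP}, and its variational problem is modelled on the dual of weak optimal transport \cite{GJ}. Related estimates for stationary stresses on thin sets appear in work on anisotropic Michael--Simon inequalities \cite{DP,DGPR}.

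\section{The Cauchy problem and the local conservation laws}

By \cite{CW,TV}, (CP) has a unique maximal solution $u\in C((-T_-,T_+);\dot H^1)$ whose gradient lies, locally in time, in all the Strichartz spaces, and $E(u(t))$ is constant. For $v\in\dot H^1$ we write
\[
K(v)=\int|\nabla v|^2,\qquad P(v)=\int|v|^{2^*},\qquad e=|\nabla v|^2+|v|^{2^*},
\]
\[
\rho=|v|^2,\qquad j=2\operatorname{Im}(\bar v\nabla v),\qquad
\Sigma=\tfrac1N|v|^{2^*}I-\operatorname{Re}(\nabla v\otimes\nabla\bar v).
\]
Note that $|j|^2\le4\rho e$ and $|\nabla\rho|^2\le4\rho e$. The symbol $\nabla$ refers to $x$ only, $A:B=\tr(A^TB)$, and $\lambda_2(A)$ is the second largest eigenvalue of a symmetric matrix $A$. Unless otherwise indicated, $C$ and $c$ are positive constants depending only on $N$.

\begin{lemma}\label{lem:laws}
A solution satisfies $\partial_t\rho+\dv j=0$ and $\partial_tj=4\dv\Sigma+\nabla\Delta\rho$ in the sense of distributions. Hence, if $T<T_+$ and $X$ is a compactly supported Lipschitz vector field on $[0,T]\times\RR^N$, vanishing at $t=0$ and $t=T$, with $\nabla^2X$ bounded, then
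\begin{equation}\label{virial}
4\iint\nabla X:\Sigma=\iint\partial_tX\cdot j+\iint\nabla\dv X\cdot\nabla\rho .
\end{equation}
\end{lemma}

\begin{proof}
Mollify the equation in $x$ and make the usual computation. The nonlinear terms pass to the limit because, locally in time, $u\in L^\infty_tL^{2^*}_x$ and $\nabla u\in L^2_tL^{2^*}_x$, so that $|u|^{4/(N-2)}u$ and its gradient belong to $L^2_tL^{2N/(N+2)}_x$.
\end{proof}

\section{Variational estimates with one direction removed}

We have $K(W)=P(W)=NE(W)$, and the sharp Sobolev inequality \cite{A,Ta} reads
\begin{equation}\label{sob}
K(v)^N\ge P(v)^{N-2}P(W)^2 .
\end{equation}
Thus $K(v)<P(v)$ implies $K(v)>K(W)$ and $P(v)>P(W)$, while $E(v)<E(W)$ implies $K(v)\ne K(W)$. Moreover, if $K(v)>K(W)$, then
\begin{equation}\label{cone}
P(v)-K(v)=\tfrac2{N-2}K(v)-2^*E(v)\ge2^*\bigl(E(W)-E(v)\bigr).
\end{equation}

\begin{lemma}\label{lem:aniso}
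If $K(v)<P(v)$ and $E(v)<E(W)$, then for every unit vector $\xi$,
\[
\|\xi\cdot\nabla v\|_2^2+P(v)/N\ge2E(W).
\]
\end{lemma}

\begin{proof}
Let $K_\xi=\|\xi\cdot\nabla v\|_2^2$ and $V(\xi)=K-K_\xi-\frac{N-1}NP=2E-K_\xi-P/N$. Applying \eqref{sob} after a dilation in the direction $\xi$, and optimizing, we get
\[
N^NK_\xi\Bigl(\frac{K-K_\xi}{N-1}\Bigr)^{N-1}\ge P^{N-2}P(W)^2 .
\]
If $V(\xi)\le0$, this gives $K_\xi P/N\ge E(W)^2$. The conclusion then holds for $\xi$, and $V(\xi)\le2E-2E(W)<0$. So $V$ never vanishes on the sphere. Its average is $\frac{N-1}N(K-P)<0$, hence it is negative everywhere.
\end{proof}

\begin{proposition}\label{prop:var}
For $0<\epsilon<\frac1{2N}$ there is $C_\epsilon$ with the following property. Let $v\in\dot H^1$, let $A$ be a Lipschitz field of symmetric matrices with $0\le A\le(1+2N\epsilon)I$, and put
\[
\mathcal R=\epsilon\int e+\int_{\{\lambda_2(A)>\epsilon\}}|v|^{2^*}+C_\epsilon\int|\nabla A|^2|v|^2 .
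\]
\begin{enumerate}[i)]
\item We have $\int(I-A):\Sigma\ge P(v)/N-2E(v)-C\mathcal R$.
\item If $E(v)<E(W)$ and $K(v)>K(W)$, then $\int(I-A):\Sigma\ge c'K(v)-C'\mathcal R$, where $c',C'>0$ depend only on $N$ and $E(v)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\tr A\le1+C\epsilon$ where $\lambda_2(A)\le\epsilon$, part i) follows from the identity
\begin{equation}\label{ident}
\int(I-A):\Sigma+2E(v)=\int\frac{2-\tr A}N|v|^{2^*}+\int A\nabla v\cdot\nabla\bar v .
\end{equation}
In ii) we have $K<P$ by \eqref{cone}. If $P\ge4NE(W)$, we conclude by i). Otherwise $K$ and $|\int(I-A):\Sigma|$ are at most $C$, so we may assume that $\mathcal R$ is small compared with $E(W)-E(v)$.

On the space of symmetric matrices take Lipschitz functions $\chi_i\ge0$, adapted to a grid, with $\sum\chi_i^2=1$ and supports of diameter at most $\epsilon$. We choose them with values in $\{0,1\}$ outside a periodic set of density at most $\epsilon$. Put $v_i=\chi_i(A)v$. Averaging over translations of the grid, we can arrange that $0\le P(v)-\sum P(v_i)\le\epsilon P(v)$. Also
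\[
0\le\sum K(v_i)-K(v)=\sum\int|\nabla(\chi_i(A))|^2|v|^2\le\epsilon\mathcal R
\]
if $C_\epsilon$ is large. Hence $\sum E(v_i)<E(W)$ and, by \eqref{cone}, $\sum(K-P)(v_i)<0$. A piece with $K\ge P$ has nonnegative energy. So some piece $v_{i_0}$ satisfies the hypotheses of Lemma \ref{lem:aniso}.

For each $i$ with $v_i\neq0$, pick a value of $A$ in the support of $\chi_i$. Let $\xi_i$ be a unit eigenvector for its largest eigenvalue, and let $\theta_i$ be the minimum of that eigenvalue and $1$. Where $\chi_i(A)\ne0$ we have $A\ge\theta_i\xi_i\otimes\xi_i-\epsilon I$ and $\tr A\le\theta_i+C\epsilon+C1_{\{\lambda_2(A)>\epsilon\}}$. Therefore \eqref{ident} is at least
\[
\sum_i\Bigl[\theta_i\Bigl(\|\xi_i\cdot\nabla v_i\|_2^2+\frac{P(v_i)}N\Bigr)+(1-\theta_i)\frac{2P(v_i)}N\Bigr]-C\mathcal R .
\]
Every bracket is nonnegative, and the one with $i=i_0$ is at least $2E(W)$. Thus $\int(I-A):\Sigma\ge2(E(W)-E(v))-C\mathcal R$, which proves ii).
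\end{proof}

\section{The mass density and its boxes}

From now on $u\ne0$ is a solution with $T_+=\infty$. Given $T>0$, we work in the slab $\mathcal S=[0,T]\times\RR^N$, with points $z=(t,x)$, and $\iint$ denotes integration over $\mathcal S$. Let $w_r(x)=(1+|x|/r)^{-5/2}$ and, with convolutions in $x$,
\[
\Theta(z,r)=\frac{w_r*\rho}{r^2},\qquad v_r(z)=\frac{w_r*|j|}{w_r*\rho},\qquad v_*=\sup_{r>0}v_r .
\]
Directly from the definitions and the continuity equation,
\begin{equation}\label{scale}
(s/r)^{1/2}\le\frac{\Theta(z,s)}{\Theta(z,r)}\le(r/s)^2\qquad(s\le r),
\end{equation}
\begin{equation}\label{logder}
|\nabla\log\Theta(z,r)|\le3/r,\qquad|\partial_t\log\Theta(z,r)|\le3v_r(z)/r .
\end{equation}
Since $w_1\in L^{N/2}$, approximating $u(t)$ in $L^{2^*}$ by test functions shows that
\begin{equation}\label{decay}
\Theta(z,r)\to0\quad\text{as }r+r^{-1}+|x|\to\infty,\quad\text{locally uniformly in }t.
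\end{equation}
The function $v_*$ is dominated by the centered maximal function of $|j|/\rho$ for the measure $\rho\,dx$. This operator is bounded on $L^2(\rho\,dx)$ with a dimensional constant \cite[Theorem 2.19]{Ma}, so $\int\rho v_*^2\le CK$. Hence the measure $d\mu=(e+\rho v_*^2)\,dx\,dt$ on $\mathcal S$ has total mass $\|\mu\|$ satisfying
\begin{equation}\label{mu}
\int_0^TK\,dt\le\|\mu\|\le C\int_0^T(K+P)\,dt .
\end{equation}
For $\kappa>0$ let $h_\kappa(z)=\sup\{r:\Theta(z,r)\ge\kappa\}$, with $\sup\emptyset=0$. By \eqref{scale},
\begin{equation}\label{hsep}
h_\kappa\le(\kappa'/\kappa)^{1/2}h_{\kappa'}\qquad(\kappa'\le\kappa).
\end{equation}

\begin{lemma}\label{lem:h}
For $t\ge0$ we have, with $C_{u,\kappa}$ independent of $t$,
\[
\int_{\{h_\kappa=0\}}|u|^{2^*}dx\le C\kappa^{\frac2{N-2}}K,\qquad
\int\rho\,h_\kappa^2\,dx\le C_{u,\kappa}+C\Bigl(\int_0^tK^{1/2}\Bigr)^2 .
\]
\end{lemma}

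\begin{proof}
The first bound is Hedberg's argument \cite{He}. Let $f$ be the Hardy--Littlewood maximal function of $|\nabla u|$. Where $h_\kappa=0$ we have $|u|\le Crf+C\kappa^{1/2}r^{1-N/2}$ for all $r$, whence $|u|^{2^*}\le C\kappa^{2/(N-2)}f^2$.

For the second, let $h=\sup_{r\ge r_0}r\phi(\Theta(z,r)/\kappa)$, where $\phi$ is Lipschitz and increases from $0$ on $[0,\frac12]$ to $1$ on $[1,\infty)$. By \eqref{logder}, $|\nabla h|\le C$ and $|\partial_th|\le Cv_*$. By \eqref{decay}, $h\le h_{\kappa/2}$ is bounded and compactly supported, locally in time. So $U=\int\rho h^2$ satisfies $|U'|\le C(UK)^{1/2}$. Integrate and let $r_0\to0$.
\end{proof}

Put $c_r=r^{-1}+\sup_{s\ge r}v_s$. This function is locally bounded, since $v_s^2\le4K/(w_s*\rho)$. It satisfies
\begin{equation}\label{clock}
c_r\le c_s\le(r/s)^{5/2}c_r\quad(s\le r),\qquad c_r(t,x')\le(1+|x-x'|/r)^5c_r(t,x).
\end{equation}
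The \emph{box} of center $z=(t,x)$ and radius $r$ is
\[
Q(z,r)=\Bigl\{(t',x')\in\mathcal S:\ |x'-x|<r,\ \Bigl|\int_t^{t'}c_r(\tau,x)\,d\tau\Bigr|<r\Bigr\}.
\]
It increases with $r$, and its duration is at most $2r^2$. Let $C_0=500$.

\begin{lemma}\label{lem:box}
\begin{enumerate}[i)]
\item If $s\le r$ and $Q(z,s)$ meets $Q(z',r)$, then $Q(z,s)\subset Q(z',C_0r)$.
\item If $z'\in Q(z,r)$ and $s\ge r$, then $|\log\Theta(z',s)-\log\Theta(z,s)|\le6r/s$.
\item If the boxes $Q(z_\iota,r)$ are disjoint and $\lambda\ge1$, no point lies in more than $C_\lambda$ of the boxes $Q(z_\iota,\lambda r)$.
\item For a bounded set $Y\subset\mathcal S$ and $r>0$ there is a Lipschitz function $0\le\chi\le1$, smooth in $x$, equal to $1$ on $\bigcup_YQ(y,2r)$ and vanishing with its derivatives outside $\bigcup_YQ(y,C_0r)$, such that $r|\nabla\chi|+r^2|\nabla^2\chi|\le C$ and $r|\partial_t\chi|\le C(r^{-1}+v_*)$.
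\end{enumerate}
\end{lemma}

\begin{proof}
Part i) follows from \eqref{clock}, as $1+2\cdot3^5<C_0$. Part ii) follows from \eqref{logder}. In iii), let $(t_0,x_0)$ be the common point and use the measure $c_r(t,x_0)\,dt\,dx$. By \eqref{clock}, each of the boxes $Q(z_\iota,r)$ involved, and also their union, has measure comparable to $r^N\min\{r,\int_0^Tc_r(t,x_0)\,dt\}$. For iv), take a Lipschitz $\phi$ decreasing from $1$ on $[0,15]$ to $0$ on $[16,\infty)$, and mollify
\[
\sup_{(t,x)\in Y}\phi\Bigl(\frac{|x'-x|}r+\frac1r\Bigl|\int_t^{t'}c_r(\tau,x)\,d\tau\Bigr|\Bigr)
\]
in $x'$ at scale $r$.
\end{proof}

Fix a dimensional constant $L\ge C_0^5$, large enough for Lemma \ref{lem:hardy}. For $k\in\mathbb Z$ set
\[
s_k=L^{-k},\quad Q_k(z)=Q(z,s_k),\quad\Theta_k(z)=\Theta(z,s_k),\quad\Theta_k^*(z)=\sup_{s\ge s_k}\Theta(z,s).
\]
By \eqref{scale} and Lemma \ref{lem:box} ii), there is $C_2$ such that
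\begin{equation}\label{harnack}
C_2^{-1}\le\Theta(z',s)/\Theta(z,s)\le C_2\qquad\text{for }z'\in Q_{k-1}(z),\ s\ge s_k .
\end{equation}
We will use \emph{Vitali's lemma} in the following form. A family of boxes whose radii are of the form $\lambda s_k$, with $\lambda$ fixed and $k$ bounded below, has a countable disjoint subfamily such that every box meets a selected box of radius at least its own. It then lies in the $C_0$-fold enlargement of that box.

Call $(y,k)$ a \emph{drop} if $\Theta_k(y)<L^{-1/4}\Theta_{k-1}(y)$. Away from drops, the mass is controlled by oscillation. Let $\phi_r$ be a radial mollifier supported in $B(0,r)$ and let $o_k=s_k^{-2}|u-\phi_{s_{k-1}}*u|^2$. By Plancherel's theorem,
\begin{equation}\label{osc}
\sum_k\iint o_k\le C\|\mu\| .
\end{equation}

\begin{lemma}\label{lem:hardy}
If $(y,k)$ is not a drop and $z=(t,x)\in Q(y,C_0^3s_k)$, then
\[
\Theta_k(z)\le C\int_{B(x,s_{k-1})}o_k(t)\le Cs_k^{-2}\int_{B(x,2s_{k-1})}\rho(t).
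\]
\end{lemma}

\begin{proof}
Let $s=s_k$. On $B(x,Ls)$ we have $|\phi_{Ls}*u|^2\le C(Ls)^{2-N}\Theta_{k-1}(z)$. Since $N>5/2$, $\int_{B(0,Ls)}w_s\le CL^{-5/2}(Ls)^N$. Outside $B(0,Ls)$ we have $w_s\le CL^{-5/2}w_{Ls}$. Thus
\[
\Theta_k(z)\le2\int_{B(x,Ls)}o_k+CL^{-1/2}\Theta_{k-1}(z).
\]
By \eqref{scale} and Lemma \ref{lem:box} ii), $\Theta_{k-1}(z)\le CL^{1/4}\Theta_k(z)$. None of these constants depends on $L$, so the last term is absorbed for large $L$. The second inequality is immediate.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $\kappa>0$ and let $T$ be large, depending on $u$ and $\kappa$. If $k$ is the first index with $\Theta_k(y)\ge\kappa$, then $\mu(Q(y,2s_{k-1}))\ge c_\kappa s_k^2$.
\end{lemma}

\begin{proof}
Let $y=(t,x)$ and $s=s_k$, and let $\mathcal I$ be the time interval of $Q_k(y)$. As $(y,k)$ is not a drop, $B(x,2s_{k-1})$ carries mass at least $c\kappa s^2$ at each time $t'\in\mathcal I$. H\"older's inequality and \eqref{clock} give
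\[
\int_{B(x,2s_{k-1})}(|u|^{2^*}+\rho v_*^2)(t')\ge c_\kappa s^2c_s(t',x)^2\ge c_\kappa s\,c_s(t',x).
\]
If $\mathcal I\ne[0,T]$, then $\int_{\mathcal I}c_s(t',x)\,dt'\ge s$ and we are done. If $\mathcal I=[0,T]$, then $2s^2\ge T$ and $\Theta((0,x),s)\ge c\kappa$. For large $T$ this contradicts \eqref{decay}.
\end{proof}

\section{Existence of concentration trees}

\begin{defn}
A \emph{tree} consists of a pair $(z,k)$, a nonempty set $Y\subset Q(z,C_0s_k)$ and a bounded function $l:Y\to\{k+1,k+2,\dots\}$. We associate to it the decreasing sets
\[
\Omega_k=Q(z,C_0^3s_k),\qquad\Omega_i=\bigcup_{l(y)\ge i}Q(y,C_0s_i)\quad(i>k),
\]
and its \emph{crown} $S=\bigcup_{y\in Y}Q_{l(y)}(y)$.
\end{defn}

This section is devoted to the following result.

\begin{proposition}\label{prop:trees}
Let $\epsilon,\eta,\kappa\in(0,1)$ and let $\Lambda$ be large. There is $\kappa'\in(0,\kappa)$ such that the following holds for all large $T$. If $F\subset\{h_\kappa>0\}$ is a Borel set with $\mu(F)\ge\epsilon\|\mu\|$, there is a finite family of trees with these properties.
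\begin{enumerate}[(a)]
\item The top boxes $\Omega_k$ have overlap at most $C$, and $\sum_{\rm trees}\mu(F\cap S)\ge c\mu(F)$.
\item In each tree, $s_k\le h_{\kappa'}$ on $\Omega_k$, and $h_\kappa\le s_i$ on $\Omega_i$ for all $i\ge k$.
\item For each tree there are countably many balls $B(x_\iota,r_\iota)$ with $\sum r_\iota^2\le Cs_k^2/\Lambda$, such that every $y\in Y$ satisfies one of:
\begin{enumerate}[(c1)]
\item $\Theta_{l(y)}(y)\ge\Lambda\Theta_k(z)$, and $(y,l(y))$ is not a drop;
\item $Q_{l(y)}(y)\subset[0,T]\times B(x_\iota,r_\iota)$ for some $\iota$.
\end{enumerate}
\item $\displaystyle\sum_{\rm trees}\sum_{i\ge k}s_i^{-2}\iint_{\Omega_i}\rho\le\eta\|\mu\|$.
\end{enumerate}
\end{proposition}

The difficulty lies in (d), which can fail if the trees cross long sequences of drops. We first try trees that avoid such sequences. If these do not capture enough of $F$, we show that long sequences of drops are rare enough to be crossed.

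\begin{proof}
Let $\nu=\mu|_F$, regarded as an outer measure, and put
\[
D_k(y)=s_k^{-2}\nu(Q_k(y)),\qquad\Psi_k=\Theta_kD_k^{1/10},\qquad C_1=2^{10}L^{22}.
\]
Define $\alpha$ and $\Lambda'$ by $\Lambda^{3\alpha}=2$ and $C_1(\Lambda/\Lambda')^\alpha=\frac14$. Fix a large integer $n$ with $L^{n/8}\ge L^3\Lambda\Lambda'$.

\smallskip
\underline{Step 1}: choice of levels.
To each $b\in(0,1)$ we attach a number $a=a(b)$, much smaller than $b/\Lambda$. It depends only on $b,\epsilon,\eta,\Lambda$ and is fixed in Step 5. Let $J(b)=[L^{-3n}a,L^nb]$. Choose $m$ values of $b$ for which the intervals $J(b)$ are disjoint subsets of $(0,\kappa)$, and let $\kappa'$ be their lowest endpoint. By \eqref{osc}, one of these values, which we now fix, satisfies $\sum_k\iint_{\{\Theta_k^*\in J(b)\}}o_k\le C\|\mu\|/m$.

Let $U_k$ be the union of the boxes $Q(y,C_0^3s_k)$ such that $(y,k)$ is not a drop and $L^{-2n}a\le\Theta_k^*(y)\le L^{n/2}b$. Cover each time slice of $U_k$ by balls of radius $s_k$ with $s_k$-separated centers in that slice. Lemma \ref{lem:hardy} and \eqref{harnack} give $\sum_ks_k^{-2}\iint_{U_k}\rho\le C\|\mu\|/m$. So the sets $\widetilde U_i=U_{i-n}\cup\dots\cup U_i$ satisfy
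\begin{equation}\label{cheap}
\sum_is_i^{-2}\iint_{\widetilde U_i}\rho\le CnL^{2n}\|\mu\|/m .
\end{equation}
We take $m$ so large that, for trees with the overlap in (a), the sets $\Omega_i\cap\widetilde U_i$ contribute at most $\frac\eta2\|\mu\|$ to (d). All our trees will have $\Theta_i^*\in J(b)$ on $\Omega_i$, which gives (b).

For $y\in F$, define $k_+=k_+(y)$ by requiring that $k_++2$ be the first index with $\Theta_k(y)\ge b$. Then $\Theta_{k_+}(y)\ge L^{-4}b$ and $\Theta^*_{k_+}(y)\le Cb\le1$. If $D_{k_+}(y)<d$, Lemma \ref{lem:lower} gives
\[
\nu(Q(y,2C_0s_{k_++1}))\le C_bd\,\mu(Q(y,2s_{k_++1})).
\]
By Vitali's lemma these points have measure at most $C_bd\|\mu\|$. Hence there is $F_0\subset F$, with $\nu(F\setminus F_0)\le\nu(F)/4$, on which $k_+$ is bounded and
\begin{equation}\label{psi0}
\Psi_{k_+}(y)\ge\psi_0=\psi_0(b,\epsilon)>0 .
\end{equation}

\smallskip
\underline{Step 2}: trees without long sequences of drops.
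Let $g_i(y)\in[0,1]$ be a fixed $1$-Lipschitz function of $\log(\Theta_{i-n}(y)/\Theta_i(y))$. We take it equal to $0$ when the quotient is at most $L^{n/8}$, and to $1$ when the quotient is at least $L^{n/5}$. Choose $k_0$ with $\Theta_{k_0}^*<\kappa'$ on $\mathcal S$, and set
\[
G_k=\sum_{k_0<i\le k}g_i,\qquad\Phi_k=2^{G_k/n}\Psi_k .
\]
Since $\Theta_k\le L^2\Theta_{k-1}$ and $D_k\le L^2D_{k-1}$, we have $\Phi_k\le C\Phi_{k-1}$. At a drop, $\Phi_k\le2L^{-1/20}\Phi_{k-1}\le\Phi_{k-1}$. Call $(z,k)$ \emph{regular} if it is not a drop and $0<\nu(Q_{k-1}(z))\le C_1\nu(Q_k(z))$. We see that
\begin{equation}\label{incr}
\Phi_k(z)>\Phi_{k-1}(z)\quad\Longrightarrow\quad(z,k)\text{ is regular}.
\end{equation}
If $y\in Q(z,C_0s_k)$, Lemma \ref{lem:box} ii) gives $|G_k(y)-G_k(z)|\le C$. If moreover $(z,k)$ is regular, then $D_k(y)\le C_1D_k(z)$ and $\Phi_k(y)\le C\Phi_k(z)$.

Call $(z,k)$ \emph{admissible} if it is regular, $z\in F_0$, $k\le k_+(z)$ and $\Theta_k^*(z)\ge a$. For such a pair and $y\in Q(z,C_0s_k)$, let $l(y)$ be the first $l>k$ at which
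\[
\Theta_l(y)\ge\Lambda\Theta_k(z),\quad\text{or}\quad D_l(y)\ge\Lambda D_k(z),\quad\text{or}\quad\Theta_l(y)\le\Theta_k(z)/\Lambda' .
\]
It is bounded, by \eqref{decay}. We say that $y$ \emph{rises} if one of the first two inequalities holds at $l(y)$, and that it \emph{falls} otherwise. For $k\le i\le l(y)$,
\begin{equation}\label{range}
(L\Lambda')^{-1}\le\Theta_i(y)/\Theta_k(z)\le L^2\Lambda,\qquad D_i(y)\le L^2\Lambda D_k(z).
\end{equation}
Thus $g_i(y)=0$ for $k+n\le i\le l(y)$, and $G_{l(y)}(y)-G_k(y)\le n$. As $\Lambda$ is large,
\begin{equation}\label{phirange}
\begin{aligned}
\Phi_i(y)&\le\Lambda^2\Phi_k(z)&&\text{for }k\le i\le l(y),\\
\Phi_{l(y)}(y)&\le C\Lambda^{1/10}\Phi_k(z)/\Lambda'&&\text{if $y$ falls}.
\end{aligned}
\end{equation}
The rising points, if there are any, form a tree with top $(z,k)$. It satisfies (c). Indeed, points for which the first inequality holds satisfy (c1). For the others we apply Vitali's lemma to the boxes $Q_{l(y)}(y)\subset Q_{k-1}(z)$. The selected ones satisfy $\Lambda D_k(z)\sum s_{l(y)}^2\le C_1D_k(z)s_k^2$, and their enlargements give (c2). Call $(z,k)$ \emph{good} if the crown of this tree has $\nu(S)\ge\frac18\nu(Q_k(z))$.

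Suppose that the points $z$ occurring in good pairs have measure at least $\nu(F)/4$. Apply Vitali's lemma to the top boxes $Q(z,C_0^3s_k)$. The corresponding boxes $Q_{k-1}(z)$ cover these points, and $\nu(Q_{k-1}(z))\le8C_1\nu(S)$. So a finite subfamily satisfies (a). In each tree $a/C\le\Theta_i^*\le C\Lambda b$ on $\Omega_i$. If $i<k+n$, then $\Omega_i\subset\Omega_k\subset U_k$. If $k+n\le i\le l(y)$, then by \eqref{range} one of the pairs $(y,i-n+1),\dots,(y,i)$ is not a drop. In both cases $\Omega_i\subset\widetilde U_i$, and (d) follows from \eqref{cheap}.

We may therefore assume that the set $F_1$ of points of $F_0$ occurring in no good pair satisfies $\nu(F\setminus F_1)\le\nu(F)/2$.

\smallskip
\underline{Step 3}: on $F_1$, large increases of $\Phi$ are rare.
For $p>0$, let $\Gamma(p)$ be the supremum of $\nu(Z)/\nu(Q_k(z))$ over admissible pairs with $z\in F_1$, where
\[
Z=\{y\in F_1\cap Q(z,C_0s_k):\ \Theta_k^*(y)\ge a,\ k\le k_+(y),\ \Phi_{k_+}(y)\ge p\Phi_k(z)\}.
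\]
Then $\Gamma\le C_1$, and $\Gamma$ vanishes for large $p$ because $k_+-k_0$ is bounded.

Let $p>\Lambda^2$ and $y\in Z$. By \eqref{phirange}, $l(y)<k_+(y)$. If $y$ rises, let $l'$ be the first index after $l(y)$ with $\Phi_{l'}(y)>\Lambda^2\Phi_k(z)$. If $y$ falls, let $l'$ be the first index after $l(y)$ with $\Phi_{l'}(y)>\Phi_{l'-1}(y)$. In both cases $l'\le k_+(y)$, and $(y,l')$ is admissible by \eqref{incr}. The quotient $\Phi_{l'}(y)/\Phi_k(z)$ is at most $\Lambda^3$ in the first case, and at most $\Lambda/\Lambda'$ in the second.

Apply Vitali's lemma to the boxes $Q_{l'}(y)$, separately in the two cases. In the first, the selected boxes lie in the crown of a pair that is not good. In the second they lie in $Q_{k-1}(z)$. Each $y\in Z$ is covered by the enlargement of a selected box whose index is in $(k,k_+(y)]$. Hence
\[
\Gamma(p)\le\tfrac18\Gamma(p/\Lambda^3)+C_1\Gamma(p\Lambda'/\Lambda)\qquad(p>\Lambda^2).
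\]
By the choice of $\alpha$ and $\Lambda'$, the finite number $\gamma=\sup_pp^\alpha\Gamma(p)$ satisfies $\gamma\le\max\{2C_1,\gamma/2\}$. Thus $\Gamma(p)\le2C_1p^{-\alpha}$.

Put $m_k(y)=G_{k_+}(y)-G_k(y)$. For $\psi>0$ and an integer $q\ge0$, consider the points $y\in F_1$ having a regular pair $(y,k)$ with
\[
k\le k_+(y),\qquad\Theta_k^*(y)\ge C_2a,\qquad m_k(y)\ge qn,\qquad\Psi_k(y)\le\psi2^{q/2}.
\]
Apply Vitali's lemma to their boxes $Q_k(y)$. Each such $y$ lies in $Q(z,C_0s_k)$ for a selected pair $(z,k)$ whose index is at most its own. Then $\Theta_k^*(y)\ge a$ and $m_k(y)\ge qn$, so \eqref{psi0} gives $\Phi_{k_+}(y)\ge c(\psi_0/\psi)2^{q/2}\Phi_k(z)$. These points therefore have measure at most $C(\psi/\psi_0)^\alpha2^{-\alpha q/2}\nu(F)$.

Choose $\psi\le\psi_0$ so that the sum of these bounds over $q$ is at most $\nu(F)/4$, and remove all these points from $F_1$. The remaining set $F_2$ has $\nu(F_2)\ge\nu(F)/4$. We claim that
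\begin{equation}\label{key}
\Psi_k(y)\ge c\psi\,2^{m_k(y)/(2n)}\qquad\text{if }y\in F_2,\ k\le k_+(y),\ \Theta_k^*(y)\ge C_2a .
\end{equation}
This holds for regular pairs by construction, and for $k=k_+$ by \eqref{psi0}. In general, let $k'$ be the first index in $(k,k_+]$ at which $\Phi$ increases, or $k_+$ if there is none. Then $\Phi_k\ge c\Phi_{k'}$, that is, $\Psi_k\ge c2^{(m_k-m_{k'})/n}\Psi_{k'}$, and \eqref{key} follows. Note that $\psi$ does not depend on $a$.

\smallskip
\underline{Step 4}: trees covering $F_2$.
For $y\in F_2$, let $k_-(y)$ be the first index with $\Theta_k^*(y)\ge C_2^2a$. Let $k(y)$ be the largest $k$ such that $Q_{k-2}(y)$ contains some $y'\in F_2$ with $k_-(y')\ge k$. Then $k(y)\ge k_-(y)$ and $C_2^2a\le\Theta^*_{k(y)}(y)\le Ca$.

If the boxes $Q(y,C_0^3s_{k(y)})$ and $Q(\tilde y,C_0^3s_{k(\tilde y)})$ meet, then $|k(y)-k(\tilde y)|\le1$. For if $k(\tilde y)\ge k(y)+2$, the point $y'$ defining $k(\tilde y)$ lies in $Q_{k(y)-1}(y)$, against the maximality of $k(y)$.

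For each $k$ choose a maximal disjoint family of boxes $Q_k(z)$ with $z\in F_2$ and $k(z)=k$. Let $Y=F_2\cap Q(z,C_0s_k)$, and let $l(y)$ be the first $l>k$ with $\Theta_l(y)\ge\Lambda\Theta_k(z)$. It exists and is bounded, since $\Lambda a\ll b$. These trees satisfy (c1), and their crowns cover $F_2$. Their top boxes have bounded overlap, by the previous paragraph and Lemma \ref{lem:box} iii). So a finite subfamily satisfies (a). Moreover
\begin{equation}\label{band}
C_2a\le\Theta_i^*\le C\Lambda a\quad\text{on }Q(y,C_0^4s_i),\qquad\text{for }y\in Y,\ k\le i\le l(y).
\end{equation}
As $z\in Y$, this gives (b).

\smallskip
\underline{Step 5}: proof of (d) for these trees.
Each $\Omega_i$ is covered by the boxes $Q(y,C_0^3s_i)$ with $(y,i)$ as in \eqref{band}. Call such a pair \emph{deep} if $\Theta_{i-n}(y)>L^{n/4}\Theta_i(y)$. If it is not deep, its box lies in $\widetilde U_i$, and \eqref{cheap} applies. If it is deep, then $g_i=1$ on $Q_{i-1}(y)$, by \eqref{harnack}.

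For each $i$ select a maximal family of deep pairs, from all the trees, with disjoint boxes $Q(y,C_0^3s_i)$. A box of radius $C_0^4s_i$ has duration at most $Cs_i^2$. So by \eqref{band} the deep pairs contribute at most $C\Lambda a\sum s_i^2$ to (d), the sum being over the selected pairs. It suffices to prove that
\begin{equation}\label{content}
\sum s_i^2\le C_{\psi,n}\,\nu(F),
\end{equation}
and then to choose $a$ with $C\Lambda aC_{\psi,n}\le\eta/2$.

Given a selected pair $(y,i)$, start with $y'=y$ and write $q=1+m_i(y')$. If $Q(y',s_i/q)$ contains a point of $F_2$ at which $1+m_i>2q$, move $y'$ to that point, update $q$, and repeat. The radii decrease geometrically, so $y'$ remains in $Q(y,C_0s_i)$ by \eqref{clock}. There $k_+(y')\ge i+10$, by \eqref{band} and the smallness of $a$. The procedure stops because $m_i$ is bounded. With the final $y'$ and $q$, put
\[
Q'=Q(y',s_i/(C_0q))\subset Q(y,C_0^2s_i).
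\]
Let $i'$ be the first index with $s_{i'}\le s_i/(C_0q)$. Then
\[
i'-i\le2+\log_Lq\le\max\{q-1,10\}\le k_+(y')-i .
\]
So \eqref{key} applies to $(y',i')$, where $\Theta_{i'}\le1$ and $m_{i'}\ge q-3-\log_Lq$. Thus $D_{i'}(y')$ is exponentially large in $q$, and in particular $\nu(Q')\ge c_{\psi,n}\,q^2s_i^2$.

Now consider the boxes $Q'$ with $2^\tau\le q<2^{\tau+1}$. Those with the same $i$ are disjoint. Suppose that some of them, with indices $i_1<\dots<i_\beta$, have a common point, and let $y''$ be the center of the last one. By Lemma \ref{lem:box} i), $y''$ belongs to $Q(y',s_i/q)\subset Q_{i-1}(y)$ for each of them. Hence $g_{i_2}(y'')=\dots=g_{i_\beta}(y'')=1$, while $1+m_{i_1}(y'')\le2^{\tau+2}$ by the stopping rule. So $\beta\le2^{\tau+2}$, and
\[
\sum s_i^2\le c_{\psi,n}^{-1}\sum_{\tau\ge0}4^{-\tau}2^{\tau+2}\nu(F).
\]
This is \eqref{content}.
\end{proof}

\section{The virial theorem and blow-up}

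Let $\omega:[0,T]\to[0,1]$ be Lipschitz, with $\omega(0)=\omega(T)=0$. We call $\omega$ a \emph{$\kappa$-cutoff} if $\iint\omega'(t)^2\rho\,h_\kappa^2\le\|\mu\|$. Both theorems of the introduction will follow from the next one, in which nothing is assumed about the energy.

\begin{theorem}\label{thm:virial}
Let $0<\epsilon<\frac1{2N}$ and $\eta>0$. There is $\kappa_0>0$ such that, for all large $T$ and every $\kappa_0$-cutoff $\omega$, there is a Lipschitz field of symmetric matrices $0\le A\le(1+2N\epsilon)I$ on $\mathcal S$ with
\[
\iint\omega\,(I-A):\Sigma\le C\epsilon\|\mu\|,\quad
\iint_{\{\lambda_2(A)>\epsilon\}}|u|^{2^*}\le C\epsilon\|\mu\|,\quad
\iint|\nabla A|^2\rho\le\eta\|\mu\| .
\]
\end{theorem}

We reach $A$ from $I$ in finitely many steps. Call a field of symmetric matrices \emph{$\kappa$-slow} if it is Lipschitz, smooth in $x$ with $\nabla^2A$ bounded, and
\[
h_\kappa|\nabla A|+h_\kappa^2|\nabla^2A|\le1,\qquad\iint\rho\,h_\kappa^2|\partial_tA|^2\le\|\mu\| .
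\]

\begin{proposition}\label{prop:round}
For $0<\epsilon<\frac1{2N}$ there is $c_\epsilon>0$ with the following property. Given $\kappa,\eta\in(0,1)$, there is $\kappa'\in(0,\kappa)$ such that the following holds for large $T$. Let $\omega$ be a $\kappa'$-cutoff, let $0\le A\le2I$ be $\kappa'$-slow, and assume that
\begin{equation}\label{unfinished}
\mu\{h_\kappa>0,\ \lambda_2(A)>\epsilon\}\ge\epsilon\|\mu\| .
\end{equation}
Then there is $H\ge0$ such that $A-H+\epsilon(\tr H)I$ is nonnegative and $\kappa$-slow, and
\[
\int\tr H\,d\mu\ge c_\epsilon\|\mu\|,\quad
\iint\omega H:\Sigma\le\epsilon\int\tr H\,d\mu,\quad
\iint|\nabla H|^2\rho\le\eta\|\mu\| .
\]
\end{proposition}

We first deduce the theorem from the proposition.

\begin{proof}[Proof of Theorem \ref{thm:virial}]
We may assume $\eta<1$. Fix an integer $p>2N/c_\epsilon$. Let $\kappa_p=\epsilon^N$, and let $\kappa_{i-1}$ be the number $\kappa'$ given by Proposition \ref{prop:round} for $\kappa_i$ and $\eta/(Cp^2)$. Starting from $A=I$, apply the proposition with $\kappa=\kappa_1,\kappa_2,\dots$ as long as \eqref{unfinished} holds.

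At each stage $A=I-\mathcal H+\epsilon(\tr\mathcal H)I$, where $\mathcal H\ge0$ is the sum of the fields $H$ used so far. From $\tr A\ge0$ we get $\tr\mathcal H\le2N$, so $A\le(1+2N\epsilon)I$. Thus $p$ steps are impossible, and \eqref{unfinished} fails for some $\kappa\le\kappa_p$. Together with Lemma \ref{lem:h}, this gives the second inequality. The first and third follow by adding the estimates of the individual steps.
\end{proof}

The multipliers in Proposition \ref{prop:round} come from a problem in the plane.

\begin{lemma}\label{lem:planar}
Let $M\ge1$. To each positive measure $\sigma$ on $\RR^2$ of mass at most $1$ one can assign a function $b_\sigma\in C^{1,1}(\RR^2)$ so that:
\begin{enumerate}[i)]
\item $|b_\sigma|+|\nabla b_\sigma|\le C$ and $-2I\le\nabla^2b_\sigma\le C_MI$;
\item if $\sigma(B(x_0,s))\ge C_Ms^2$, then $\Delta b_\sigma\ge M$ a.e.\ in $B(x_0,s)$;
\item the difference $f=b_{\sigma'}-b_\sigma$ satisfies
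\[
\int(f^2+|\nabla f|^2)\,d\sigma\le-C_M\int f\,d(\sigma'-\sigma).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<\beta<1$, let $\mathcal G_\beta$ be the set of integrable $g\ge0$ such that $g+\frac\beta2|y|^2$ is convex. For $g\in\mathcal G_\beta$ let
\[
a_g(x)=\max_y\bigl(-g(y)-\tfrac12|x-y|^2\bigr).
\]
The maximized function is $(1-\beta)$-strongly concave. By the standard properties of the Legendre transform, the maximum point is $y_g(x)=x+\nabla a_g(x)$, and
\[
-I\le\nabla^2a_g\le\tfrac\beta{1-\beta}I,\qquad-\sup g\le a_g\le0,\qquad|\nabla a_g|^2\le2|a_g| .
\]
Since $g\ge g(y)/2$ on a half disc of radius $g(y)^{1/2}$ centered at $y$, we also have $\int g\ge\frac\pi4(\sup g)^2$.

Fix $\beta_2<\beta_1<1$ with $\beta_2/(1-\beta_2)=8(M+3)$. Consider the convex set of pairs $g=(g_1,g_2)\in\mathcal G_{\beta_1}\times\mathcal G_{\beta_2}$ with $g_2\le g_1$. Writing $a_i=a_{g_i}$, we minimize on it
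\[
\mathcal J_\sigma(g)=\int b\,d\sigma+\int g_1\,dy,\qquad b=\exp(a_1)+\exp(a_2)-2 .
\]
As $\mathcal J_\sigma(0)=0$, only pairs with $\int g_1\le2$ matter, and for these $0\le g_i\le2$. They are equi-Lipschitz, so a minimizer exists by Ascoli's theorem and Fatou's lemma. Increasing $g_2$ decreases $a_2$. So we can choose a minimizer for which $g_2+\frac{\beta_2}2|y|^2$ is the convex envelope of $g_1+\frac{\beta_2}2|y|^2$. Let $b_\sigma$ be the corresponding $b$. Then i) holds.

For iii), let $g'$ be the minimizer for $\sigma'$. Differentiating $\mathcal J_\sigma$ at $g$ in the direction $g'-g$ gives
\[
\int(g_1'-g_1)\,dy\ge\sum_i\int\exp(a_i)\,(g_i'-g_i)(y_{g_i}(x))\,d\sigma(x).
\]
By strong concavity, $(g_i'-g_i)\circ y_{g_i}\ge a_i-a_i'+\frac{1-\beta_i}2|\nabla a_i'-\nabla a_i|^2$. The exponential is strongly convex on $[-2,0]$, so
\[
\mathcal J_\sigma(g')-\mathcal J_\sigma(g)\ge c_M\sum_i\int\bigl(|a_i'-a_i|^2+|\nabla a_i'-\nabla a_i|^2\bigr)\,d\sigma .
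\]
Adding $\mathcal J_{\sigma'}(g)-\mathcal J_{\sigma'}(g')\ge0$ yields iii).

For ii), let $x\in B(x_0,s)$ and $y_0=y_{g_2}(x)$. We claim that $g_2(y_0)<g_1(y_0)$. If not, the maximality of $y_0$ gives
\[
g_1(y)\ge g_2(y)\ge g_1(y_0)+(x-y_0)\cdot(y-y_0)-\tfrac{\beta_2}2|y-y_0|^2 .
\]
Let $d=4s^2/(1-\beta_1)$, which is at most $1$ if $C_M$ is large. Replace $g_1$ by $\max\{g_1,q\}$, where
\[
q(y)=d+g_1(y_0)+(x-y_0)\cdot(y-y_0)-\tfrac{\beta_1}2|y-y_0|^2 .
\]
This increases $\int g_1$ by at most $Cd^2/(\beta_1-\beta_2)$, and increases $a_1$ nowhere. For $|x'-x|\le2s$, the new value of $a_1(x')$ is at most
\[
\max_y\bigl(-q(y)-\tfrac12|x'-y|^2\bigr)=-g_1(y_0)-\tfrac12|x'-y_0|^2-d+\frac{|x'-x|^2}{2(1-\beta_1)}\le a_1(x')-\frac d2 .
\]
Minimality forces $\sigma(B(x,2s))\le Cd/(\beta_1-\beta_2)$. For $C_M$ large this contradicts the hypothesis, and the claim is proved.

It follows that the convex envelope is affine on a segment having $y_0$ in its interior. Let $\xi$ be its direction. For small $\tau$, $y_{g_2}(x+(1-\beta_2)\tau\xi)=y_0+\tau\xi$. So $\nabla^2a_2(x)$, when it exists, has the eigenvalue $8(M+3)$. Hence $\Delta b_\sigma\ge8(M+3)\exp(-2)-3\ge M$ a.e.\ in $B(x_0,s)$.
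\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:round}]
By \eqref{unfinished} there is a constant matrix $\bar A\ge0$ with $\lambda_2(\bar A)\ge\epsilon$ such that the set
\[
F=\{h_\kappa>0,\ |A-\bar A|\le\epsilon^2/3\}
\]
has $\mu(F)\ge\epsilon_1\|\mu\|$, with $\epsilon_1=\epsilon_1(\epsilon)>0$. There is a plane, which we identify with $\RR^2$, whose orthogonal projection $\Pi$ satisfies $\bar A\ge\epsilon\Pi$.

We will choose, in this order, $M$ large depending on $\epsilon$, then $\delta$ small, then $\Lambda$ large, then $\eta_1$ and $\kappa_1<\kappa$ small. Constants $C_M$ may also depend on $\epsilon$. Proposition \ref{prop:trees}, applied with $\epsilon_1,\eta_1,\kappa_1,\Lambda$, provides $\kappa'$ and a family of trees. In Steps 1 to 3 we fix one tree, and write $R=s_k$ and $\theta=\Theta_k(z)$.

\smallskip
\underline{Step 1}: the multiplier.
Let $\chi$ be given by Lemma \ref{lem:box} iv) for the set $\{z\}$ and the radius $C_0^2R$. Let $0\le\psi\le1$ be smooth, equal to $1$ within distance $2\epsilon^2/3$ of $\bar A$ and to $0$ beyond distance $\epsilon^2$. Put $\zeta=\chi\psi(A)$. It vanishes outside $\Omega_k$, and by (b),
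\begin{equation}\label{zeta}
R|\nabla\zeta|+R^2|\nabla^2\zeta|\le C_\epsilon,\qquad R|\partial_t\zeta|\le C_\epsilon(R^{-1}+v_*+h_{\kappa'}|\partial_tA|).
\end{equation}
For $i>k$, let $\chi_i$ be given by the same lemma for $\{y:l(y)\ge i\}$ and the radius $s_i$. Define
\[
r=\delta\Bigl(R-\sum_{i>k}(s_{i-1}-s_i)\chi_i\Bigr).
\]
The sum is finite, $\chi_i=1$ on $\Omega_{i+1}$, and $\chi_i=0$ outside $\Omega_i$. So on $\Omega_i\setminus\Omega_{i+1}$,
\begin{equation}\label{radius}
\delta s_i\le r\le L\delta s_i,\qquad|\nabla r|+r|\nabla^2r|\le C\delta,\qquad|\partial_tr|\le C\delta(s_i^{-1}+v_*).
\end{equation}
Also $r\le\delta R$ everywhere, and $r\le\delta s_{l(y)}$ on $Q_{l(y)}(y)$.

Fix a smooth probability density $\varphi$ supported in the unit disc, with $|\nabla\varphi|^2\le C\varphi$. For $f$ on the plane write
\[
\langle f\rangle(t,x)=\int f(\Pi x+r(t,x)\xi)\,\varphi(\xi)\,d\xi .
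\]
With $\gamma$ the standard Gaussian measure and the balls of (c), define $\sigma_t$ by
\[
\int f\,d\sigma_t=\int\langle f\rangle\zeta^2\rho\,dx+\theta R^2\int f\,d\gamma+\theta\Lambda\sum_\iota r_\iota^2f(\Pi x_\iota).
\]
By \eqref{harnack} and (c), its mass is at most $C_3\theta R^2$ for a dimensional $C_3$. Let $\tilde\sigma_t$ be the image of $\sigma_t/(C_3\theta R^2)$ under $x\mapsto x/(\delta R)$, and put $b_t(x)=(\delta R)^2b_{\tilde\sigma_t}(x/(\delta R))$. Then $|\nabla b_t|\le C\delta R$ and $-2\Pi\le\nabla^2b_t\le C_M\Pi$. Moreover $\Delta b_t\ge M$ a.e.\ on any disc of radius $s$ whose $\sigma_t$-measure is at least $C_M\delta^{-2}\theta s^2$. Our multiplier is
\[
X=\omega\zeta^2\langle\nabla b_t\rangle .
\]

\smallskip
\underline{Step 2}: if $\Lambda$ is large, then
\begin{equation}\label{sat}
\zeta=1\quad\text{and}\quad\langle\Delta b_t\rangle\ge M\qquad\text{on }F\cap S.
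\end{equation}
Let $(t,x)\in F\cap Q_l(y)$ with $l=l(y)$. This point lies in $Q(z,C_0^2R)$, so $\zeta=1$ there.

In case (c2), $r(t,x)\le s_l\le r_\iota$. The disc $B(\Pi x_\iota,2r_\iota)$ thus contains $B(\Pi x,r)$, and it has measure at least $\Lambda\theta r_\iota^2$.

In case (c1), Lemma \ref{lem:hardy} shows that $B(x,2s_{l-1})$ carries mass at least $c\Lambda\theta s_l^2$ at time $t$. By \eqref{scale}, $s_l\le CR\Lambda^{-1/2}$. Since $R|\nabla A|\le1$ on $\Omega_k$, for large $\Lambda$ we have $\zeta=1$ on this ball. Also $r\le3s_{l-1}$ on it. So the disc $B(\Pi x,5s_{l-1})$, which contains $B(\Pi x,r)$, has measure at least $c\Lambda\theta s_l^2$. In both cases \eqref{sat} follows.

\smallskip
\underline{Step 3}: the time derivative.
By the continuity equation, for a fixed function $f$,
\begin{multline}\label{dsigma}
\frac d{dt}\int f\,d\sigma_t=\int\zeta^2\langle\nabla f\rangle\cdot j
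+\int\zeta^2\langle\xi\cdot\nabla f\rangle(\rho\,\partial_tr+j\cdot\nabla r)\\
+2\int\zeta\langle f\rangle(\rho\,\partial_t\zeta+j\cdot\nabla\zeta).
\end{multline}
As $r$ is bounded below and $\zeta$ has compact support, $t\mapsto\sigma_t-\sigma_0$ is Lipschitz with values in the dual of the Hilbert space $H^1(\gamma)$. Since $\sigma_t\ge\theta R^2\gamma$, Lemma \ref{lem:planar} iii) shows that $t\mapsto b_t$ is Lipschitz with values in $H^1(\gamma)$. In particular $X$ is Lipschitz. Let $\dot b$ be the time derivative of $b_t$, let $\Omega(t)$ be the time slice of $\Omega_k$, and set
\begin{align*}
\mathcal Q(t)&=\int\zeta^2\rho\,\bigl\langle|\nabla\dot b|^2+(\delta R)^{-2}\dot b^2\bigr\rangle\,dx,\\
\mathcal E(t)&=\int_{\Omega(t)}\Bigl[\delta^2e+\rho\bigl(r^{-2}+|\partial_tr|^2+\delta^2R^2(|\partial_t\zeta|^2+\omega'^2)\bigr)\Bigr]dx .
\end{align*}
Apply Lemma \ref{lem:planar} iii) at times $t$ and $t'$, divide by $(t'-t)^2$, and let $t'\to t$. For a.e.\ $t$ we find that the right side of \eqref{dsigma}, with $f=\dot b$, is at most $-c_M\mathcal Q$. By the Cauchy--Schwarz inequality, its last two terms are at most $C_M(\mathcal Q\mathcal E)^{1/2}$ in absolute value. Hence
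\begin{equation}\label{sign}
\int\zeta^2\langle\nabla\dot b\rangle\cdot j\,dx\le C_M\mathcal E,\qquad
\mathcal Q\le C_M\Bigl(\mathcal E+\int_{\Omega(t)}e\Bigr).
\end{equation}
From \eqref{zeta}, \eqref{radius} and the bounds on $b_t$ we have
\begin{gather*}
|\nabla X-\omega\zeta^2\langle\nabla^2b_t\rangle|\le C_M\delta,\qquad|\nabla^2X|\le C_M/r,\\
|\partial_tX-\omega\zeta^2\langle\nabla\dot b\rangle|\le C_M\bigl(|\partial_tr|+\delta R(|\partial_t\zeta|+|\omega'|)\bigr).
\end{gather*}
Inserting these and \eqref{sign} into \eqref{virial}, we obtain
\begin{equation}\label{onetree}
\iint\omega\zeta^2\langle\nabla^2b_t\rangle:\Sigma\le C_M\int_0^T\mathcal E+C_M\Bigl(\mu(\Omega_k)\int_0^T\mathcal E\Bigr)^{1/2}.
\end{equation}

\smallskip
\underline{Step 4}: summation.
By \eqref{zeta}, \eqref{radius}, properties (a), (b), (d), and the hypotheses on $A$ and $\omega$,
\[
\sum_{\rm trees}\int_0^T\mathcal E\le C_\epsilon(\delta^2+\delta^{-2}\eta_1)\|\mu\| .
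\]
We take $\delta$, and later $\eta_1$, so small that this sum and the sum of the right sides of \eqref{onetree} are at most $\|\mu\|$. Define
\[
H=\tau\sum_{\rm trees}B,\qquad B=\zeta^2\bigl(\langle\nabla^2b_t\rangle+2\Pi\bigr)\ge0,
\]
where $\tau=\tau(\epsilon,M)>0$ is so small that $\tr H\le\epsilon$. By \eqref{sat}, (a) and \eqref{onetree},
\[
\int\tr H\,d\mu\ge c\tau M\epsilon_1\|\mu\|,\qquad\iint\omega H:\Sigma\le C\tau\|\mu\| ,
\]
with dimensional constants $c$ and $C$. Taking $M\ge C/(c\epsilon\epsilon_1)$ gives the first two inequalities of the proposition.

Where $H\ne0$ we have $A\ge\epsilon\Pi-\epsilon^2I$ and $H\le(\tr H)\Pi$. So
\[
A\ge\epsilon^{-1}(\tr H)A\ge H-\epsilon(\tr H)I,
\]
which is the required positivity.

Finally, $r|\nabla B|+r^2|\nabla^2B|\le C_M$. By (d), $\iint|\nabla H|^2\rho\le C_M\delta^{-2}\eta_1\|\mu\|\le\eta\|\mu\|$ for small $\eta_1$. Moving one derivative onto $\varphi$, and using $|\nabla\varphi|^2\le C\varphi$, we also get
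\[
r|\partial_tB|\le C_M\bigl(\delta R|\partial_t\zeta|+|\partial_tr|+\zeta\langle|\nabla\dot b|^2\rangle^{1/2}\bigr).
\]
So $\sum_{\rm trees}\iint\rho r^2|\partial_tB|^2\le C_M\|\mu\|$ by \eqref{sign}. By \eqref{hsep} and (b), $h_\kappa\le(\kappa_1/\kappa)^{1/2}\delta^{-1}r$ on $\Omega_k$, and $h_\kappa\le(\kappa_1/\kappa)^{1/2}h_{\kappa'}$ everywhere. Hence $A-H+\epsilon(\tr H)I$ is $\kappa$-slow if $\kappa_1$ is small.
\end{proof}

It remains to choose the time interval.

\begin{lemma}\label{lem:end}
There is no solution on $[0,\infty)$ with $\inf_tK(u(t))>0$ for which the inequality
\begin{equation}\label{coerc}
\int(I-A):\Sigma\ge c'K(v)-C'\mathcal R,\qquad v=u(t),
\end{equation}
holds, with fixed $c',C'>0$, for all $t\ge0$ and all $\epsilon$, $A$ as in Proposition \ref{prop:var}.
\end{lemma}

\begin{proof}
Suppose that $u$ is such a solution. In this proof constants may depend on $u$. Define $t_k$ by $\int_0^{t_k}K=2^k$, and let $\tau_k=t_{k+1}-t_k$, for $k\ge0$. Since $K$ is locally bounded, $\sum\tau_k=\infty$. So there are arbitrarily large $k$ with $2^{k/2}\tau_k\ge1$ and $2^{k/2}\tau_k\ge2^{i/2}\tau_i$ for all $i\le k$. For such $k$ put
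\[
T=t_{k+1},\qquad\omega(t)=\min\{t,1,(T-t)/\tau_k\}.
\]
By the Cauchy--Schwarz inequality,
\[
\int_0^TK^{1/2}\le C+\sum_{i\le k}(2^i\tau_i)^{1/2}\le C(2^k\tau_k)^{1/2}.
\]
For each $\kappa$, Lemma \ref{lem:h} then gives
\[
\iint\omega'^2\rho\,h_\kappa^2\le C_\kappa(1+\tau_k^{-1})+C2^k\le C_42^k
\]
once $k$ is large, with $C_4\ge1$ independent of $\kappa$. Take $\kappa=\kappa_0/C_4$ and use \eqref{hsep} and \eqref{mu}. We see that, for any given $\kappa_0$, $\omega$ is a $\kappa_0$-cutoff when $k$ is large.

By conservation of energy $P\le CK$, so $\|\mu\|\le C2^k$. Let $A$ be given by Theorem \ref{thm:virial}. Multiplying \eqref{coerc} by $\omega$ and integrating, we get
\[
c'(2^k-C)\le c'\int_0^T\omega K\le C(\epsilon+C_\epsilon\eta)2^k .
\]
This is false if we take $\epsilon$ small, then $\eta$ small, then $k$ large.
\end{proof}

\begin{corollary}\label{cor:blow}
If $E(u_0)<E(W)$ and $K(u_0)>K(W)$, then $T_+<\infty$ and $T_-<\infty$.
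\end{corollary}

\begin{proof}
Since $K(u(t))\ne K(W)$, continuity gives $K(u(t))>K(W)$ throughout the lifespan. Proposition \ref{prop:var} ii) yields \eqref{coerc}, so $T_+<\infty$ by Lemma \ref{lem:end}. For $T_-$, consider $\bar u(-t)$.
\end{proof}

As $K(u_0)=K(W)$ is incompatible with $E(u_0)<E(W)$, this proves i)$\Rightarrow$ii) in Theorem \ref{main}. The implication ii)$\Rightarrow$iii) is quoted from \cite{KV,D,SZ,CH}, and iii)$\Rightarrow$i) is trivial.

\begin{corollary}\label{cor:bound}
If $T_+=\infty$, then $\liminf_{t\to+\infty}K(u(t))\le2(N-1)E(u_0)$.
\end{corollary}

\begin{proof}
If not, after a translation in time we have $K\ge2(N-1)E+d$ for all $t\ge0$, with $d>0$. Then $\inf K>0$: this is clear if $E\ge0$, and $K>K(W)$ if $E<0$. Moreover
\[
\frac PN-2E=\frac{K-2(N-1)E}{N-2}\ge c'K
\]
for some $c'>0$. So Proposition \ref{prop:var} i) yields \eqref{coerc}, contradicting Lemma \ref{lem:end}.
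\end{proof}

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, Structure of null sets in the plane and applications, European Congress of Mathematics, Eur. Math. Soc., 2005, 3--22.

\bibitem{Al} W. K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, Proc. Sympos. Pure Math. 44 (1986), 1--28.

\bibitem{A} T. Aubin, Probl\`emes isop\'erim\'etriques et espaces de Sobolev, J. Differential Geom. 11 (1976), 573--598.

\bibitem{CW} T. Cazenave and F. B. Weissler, The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$, Nonlinear Anal. 14 (1990), 807--836.

\bibitem{CH} P.-H. Chung and D. Han, Threshold scattering for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation, arXiv:2610.10658.

\bibitem{DGPR} G. De Philippis, L. Gennaioli, A. Pigati and F. Rindler, Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality, arXiv:2609.34573.

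\bibitem{DP} G. De Philippis and A. Pigati, Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds, arXiv:2601.10647.

\bibitem{D} B. Dodson, Global well-posedness and scattering for the focusing, cubic Schr\"odinger equation in dimension $d=4$, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 139--180.

\bibitem{DWZ} D. Du, Y. Wu and K. Zhang, On blow-up criterion for the nonlinear Schr\"odinger equation, Discrete Contin. Dyn. Syst. 36 (2016), 3639--3650.

\bibitem{DM} T. Duyckaerts and F. Merle, Dynamic of threshold solutions for energy-critical NLS, Geom. Funct. Anal. 18 (2009), 1787--1840.

\bibitem{G} R. T. Glassey, On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations, J. Math. Phys. 18 (1977), 1794--1797.

\bibitem{GJ} N. Gozlan and N. Juillet, On a mixture of Brenier and Strassen theorems, Proc. Lond. Math. Soc. 120 (2020), 434--463.

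\bibitem{He} L. I. Hedberg, On certain convolution inequalities, Proc. Amer. Math. Soc. 36 (1972), 505--510.

\bibitem{HR} J. Holmer and S. Roudenko, Divergence of infinite-variance nonradial solutions to the 3D NLS equation, Comm. Partial Differential Equations 35 (2010), 878--905.

\bibitem{KM} C. E. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case, Invent. Math. 166 (2006), 645--675.

\bibitem{KV} R. Killip and M. Visan, The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher, Amer. J. Math. 132 (2010), 361--424.

\bibitem{LY} B. Liu and B. Yang, Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$, arXiv:2612.14554.

\bibitem{MMYZZ} Z. Ma, C. Miao, K. Yang, X. Zhang and J. Zheng, Threshold and below-threshold dynamics for the energy-critical NLS: the higher-kinetic-energy regime, arXiv:2610.22447.

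\bibitem{Ma} P. Mattila, Geometry of sets and measures in Euclidean spaces, Cambridge University Press, 1995.

\bibitem{MR} F. Merle and P. Rapha\"el, Blow up of the critical norm for some radial $L^2$ super critical nonlinear Schr\"odinger equations, Amer. J. Math. 130 (2008), 945--978.

\bibitem{OT} T. Ogawa and Y. Tsutsumi, Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation, J. Differential Equations 92 (1991), 317--330.

\bibitem{SZ} Q. Su and Z. Zhao, Scattering below the ground state for the three-dimensional focusing energy-critical NLS, arXiv:2609.30228.

\bibitem{Ta} G. Talenti, Best constant in Sobolev inequality, Ann. Mat. Pura Appl. 110 (1976), 353--372.

\bibitem{TV} T. Tao and M. Visan, Stability of energy-critical nonlinear Schr\"odinger equations in high dimensions, Electron. J. Differential Equations 2005, No. 118.

\bibitem{Y} B. Yang, Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation, arXiv:2611.40675.

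\bibitem{X} Finite-time blowup for the focusing mass-critical NLS with negative energy, preprint, arXiv:2612.38282.

\end{thebibliography}
\end{document}
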